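\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newcommand{\real}{{\mathbb R}}
\newcommand{\torus}{{\mathbb T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{{\cal O}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cS}{{\cal S}}
\newcommand{\fB}{{\mathfrak B}}
\newcommand{\app}{{\rm app}}
\renewcommand{\div}{\mathop{\rm div}}
\newcommand{\curl}{\mathop{\rm curl}}
\newcommand{\dd}{\,{\rm d}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\proof}{\noindent{\bf Proof.\ }}
\def\QED{\mbox{}\hfill$\Box$}

\begin{document}

\title{Binormal motion of hollow vortex filaments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the vortex filament conjecture for hollow vortices, that is, for an
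ideal incompressible fluid circulating around a thin empty tube, without
surface tension. Take any smooth solution of the binormal flow which is a
closed embedded curve on a time interval $[0,T]$. We construct classical
solutions of the three-dimensional Euler equations with free boundary whose
core has radius $\eps$ and converges to that curve on all of $[0,T]$, as
$\eps\to0$. No symmetry, analyticity or smallness is assumed, and the curve
may be knotted. The proof combines an expansion of the core to arbitrary
order with an energy estimate in which a small correction cancels the effect
of curvature.
\end{abstract}

\section{Introduction}\label{sec1}

Slender vortices are among the most recognizable structures in
three-dimensional flows. Smoke rings, aircraft wakes and the cavitating
threads shed by propellers all keep a thin core while their axis travels and
bends. Since the work of Da Rios \cite{DR}, the axis is expected to move along
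its binormal, with a speed proportional to its curvature. For a tube of
circulation $2\pi$ and radius $\eps\ll1$, the prediction is
\begin{equation}\label{BF}
  \partial_t\gamma \,=\, \partial_s\gamma\times\partial_s^2\gamma~,\qquad
  t \,=\, \frac L2\,\hat t~,\qquad L \,=\, \log\frac1\eps~,
\end{equation}
where $s$ is arclength and $\hat t$ is the physical time. Matched asymptotic
expansions support this law and refine it \cite{MS,CT}.

The {\em vortex filament conjecture} asserts that solutions of \eqref{BF} are
indeed limits of concentrated solutions of Euler's equations, see
\cite{JS,DPMW}. The main obstacle is the time scale. Before the axis is
visibly deformed, the fluid turns about $1/(\eps^2L)$ times around it. During
all that time the curvature of the tube perturbs the core by a relative amount
$\eps$, so a direct stability estimate loses a factor $\exp(C/(\eps L))$. The
rigorous results known to us fall into three groups.

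\medskip\noindent{\bf 1)} {\em Symmetric flows}. Circles and helices move
rigidly under \eqref{BF}, and can be treated by a reduction to two dimensions.
We refer to \cite{Fr,BCM} for vortex rings, to \cite{MeS} for steady rings
bounded by a free surface or a vortex sheet, and to \cite{DPMW} for helices.

\medskip\noindent{\bf 2)} {\em Conditional results}. R.~Jerrard and C.~Seis
\cite{JS} derived \eqref{BF} for general curves, under the hypothesis that the
vorticity of the solution stays concentrated near some curve.

\medskip\noindent{\bf 3)} {\em Other equations}. Viscous filaments of general
shape are studied for short times in \cite{BGH,FIV}, and viscous rings at high
Reynolds number in \cite{GS}. For the Gross-Pitaevskii equation we refer to
\cite{PJMW}, which also contains a recent account of the classical problem.

\medskip
In this paper we prove the conjecture for {\em hollow} vortices. This model of
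the core goes back to Kelvin, Hicks and Pocklington \cite{Ke,Hi,Po}, and
describes a cavitating vortex in a liquid. The fluid fills the exterior of a
moving cavity $\Omega\subset\real^3$, and satisfies
\begin{equation}\label{Euler}
\begin{array}{ll}
  \partial_{\hat t}u+(u\cdot\nabla)u+\nabla p=0~,\quad \div u=0
    & \hbox{outside }\Omega~,\\[1mm]
  p=0~,\quad \hbox{normal velocity of }\partial\Omega=u\cdot n
    & \hbox{on }\partial\Omega~,\\[1mm]
  u\to0~,\quad p\to 1/(2\eps^2) & \hbox{as }|x|\to\infty~.
\end{array}
\end{equation}
The ambient pressure is the one for which a straight cavity with circulation
$2\pi$ has radius $\eps$. As far as we know, our result is the first
unconditional derivation of \eqref{BF} from Euler's equations for general
curves, for any model of the core. The case of a core filled with rotating
fluid is not covered, and remains open.

Our strategy comes from Th.~Gallay's work on interacting viscous vortices in
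the plane \cite{Ga}. There, the deformation of each core is computed by
inverting the linearized operator at a radial vortex, one angular mode at a
time. The remainder is then measured with an energy containing a small
nonradial correction, chosen so that its interaction with the fast rotation
cancels the strain. We apply both steps to surface waves on a curved tube. The
role of the strain is played by the curvature, and the correction is an
operator rather than a weight.

\section{The hollow vortex filament}\label{sec2}

Let $\torus=\real/\ell{\mathbb Z}$. We fix a solution
$\bar\gamma\in C^\infty([0,T]\times\torus,\real^3)$ of \eqref{BF},
parametrized by arclength, such that $\bar\gamma(t,\cdot)$ is an embedding for
all $t\in[0,T]$. The simplest form of our result is the following.

\begin{theorem}\label{thm1}
If $\eps>0$ is small enough, system \eqref{Euler} has a classical irrotational
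solution of finite energy for $0\le\hat t\le2T/L$, whose cavity is a solid
torus. As $\eps\to0$, uniformly for $t=L\hat t/2\in[0,T]$, the cavity
converges to $\bar\gamma(t,\torus)$ in the Hausdorff distance, and the velocity
(extended by zero in the cavity) satisfies
\[
  \langle\curl u,f\rangle \,\longrightarrow\,
  2\pi\int_\torus f(\bar\gamma(t,s))\cdot\partial_s\bar\gamma(t,s)\dd s~,
  \qquad f\in C_c^\infty(\real^3,\real^3)~.
\]
\end{theorem}

To describe the solution more precisely, consider a smooth family of curves
$\gamma(t,s)$ which is $C^2$-close to $\bar\gamma$. We denote by $e_0$ the unit
tangent and by $\kappa$ the curvature vector, and we set
$\lambda=|\partial_s\gamma|$ and $b=e_0\times\kappa$. We fix a smooth direct
normal frame $(\bar e_1,\bar e_2)$ along $\bar\gamma$. Let $e_1$ be the
normalized projection of $\bar e_1$ orthogonally to $e_0$, and let
$e_2=e_0\times e_1$. Near the curve we use the coordinates
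\[
  x \,=\, \gamma(t,s)+re_r~,\qquad e_r=e_1\cos\theta+e_2\sin\theta~,\qquad
  e_\theta=e_0\times e_r~.
\]
The superscript $\perp$ denotes the component orthogonal to $e_0$. All our
approximations are built from the line potentials
\[
  I_\delta[q](x) \,=\, \int_\torus
  \frac{q(s)\,\lambda(s)\dd s}{(|x-\gamma(s)|^2+\delta^2)^{1/2}}~,\qquad
  I=I_0~.
\]

\begin{lemma}\label{line}
Let $q$ be smooth. As $\varrho=r^2+\delta^2\to0$, we have
\begin{equation}\label{lineexp}
  I_\delta[q](x) \,\sim\, \sum_{k\ge0}\varrho^k
  \bigl(A_k(x)\log\varrho+B_k(x)\bigr)~,\qquad
  A_0=-q(s)\,(1-r\kappa\cdot e_r)^{-1/2}~,
\end{equation}
where $A_k,B_k$ are smooth near the curve. The expansion can be differentiated
any number of times in $x$, and in any parameter on which $\gamma,q$ depend
smoothly. It is uniform on bounded subsets of $C^\infty$.
\end{lemma}

The proof is given in Section~\ref{app}. Let $U=\frac12\curl I[e_0]$ be the
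Biot-Savart field of $\gamma$. Let $U_\delta$ be the restriction of
$\frac12\curl I_\delta[e_0]$ to the curve, which is Rosenhead's regularization
\cite{Ro}. For $q=e_0$ we have $\curl A_0=-\frac12b$ on the curve, hence
\begin{align}\label{Uexp}
  U \,&=\, \frac{e_\theta}r+\frac12(\kappa\cdot e_r)\,e_\theta
   +\frac b2\log\frac1r+U_*+\cO(r\log r)~,\\ \label{Udelta}
  U_\delta \,&=\, \frac b2\log\frac1\delta+U_*+\cO(\delta^2\log\delta)~.
\end{align}
The {\em finite part} $U_*(t,s)$ is the same in both formulas: it is the value
of $\frac12\curl B_0$ on the curve.

\begin{theorem}\label{thm2}
Fix an integer $k\ge4$. If $\eps>0$ is small enough, system \eqref{Euler} has a
classical irrotational solution of finite energy for $0\le\hat t\le2T/L$, with
cavity $\{r<\eps\rho(t,s,\theta)\}$ around a curve $\gamma=\gamma^\eps$. As
$\eps\to0$ we have $\gamma\to\bar\gamma$ in $C^\infty([0,T]\times\torus)$, and
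\begin{equation}\label{law}
  \|\rho-1\|_{C^k}\le C\eps^2L^2~,\qquad
  \Bigl|\Bigl(\partial_{\hat t}\gamma-\Bigl(\frac L2+\frac14\Bigr)b-U_*
  \Bigr)^{\!\perp}\Bigr|\le C\eps L~.
\end{equation}
In the fluid domain, $\|u-U\|_{L^\infty}\le C$ and $\|u-U\|_{L^2}\le C\eps$.
\end{theorem}

Theorem~\ref{thm1} follows, because $u$ converges in $L^1_{\rm loc}$ to the
Biot-Savart field of $\bar\gamma$. The law of motion in \eqref{law} includes
the nonlocal induction. For a circle of radius $r_0$ it gives Hicks' speed
$\frac1{2r_0}(\log\frac{8r_0}\eps-\frac12)$.

Let us explain why the core survives. In the fast time $\tau=\hat t/\eps^2$,
the particles on the surface rotate with unit angular speed. On a straight
tube, a wave with angular mode $m$ oscillates, as seen by these particles, with
a frequency $\omega_m\ge|m|^{1/2}$ \cite{Ke}. Curvature acts on the particles
as a modulation of amplitude $\eps$ and frequency $1$, which couples the modes
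$m$ and $m\pm1$. It would cause a parametric instability if
$\omega_m+\omega_{m\pm1}=1$. Such resonances do occur in a core of uniform
vorticity \cite{FH}. In a hollow core they are narrowly missed, because
$\omega_0\ge cL^{-1/2}$. We can therefore remove the term of order $\eps$ from
the energy balance, and this leaves a growth rate $C\eps^2L^2$. Over the time
$\tau_*=2T/(\eps^2L)$ the loss is a fixed power of $\eps$, which a
sufficiently accurate approximate solution can absorb.

That approximate solution is constructed in Section~\ref{sec3}, and corrected
into an exact solution in Section~\ref{sec4}. Three auxiliary lemmas are proved
in Section~\ref{app}. Throughout, $\eps$ is small and constants may depend on
$\bar\gamma$.

\section{Construction of an approximate solution}\label{sec3}

We set $R=r/\eps$. In this section, $\cO(\mu)$ denotes a function which is
bounded by $C\mu$, together with each of its derivatives in $(t,s,\theta,R)$,
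for $R$ near $1$. A {\em slow function} is a function of $(t,s)$ which is
$\cO(1)$. A map $\gamma\mapsto\cR[\gamma]$ is {\em regular} if it sends
families that are bounded in $C^\infty$, jointly with a parameter, to such
families. In that case $\gamma_1-\gamma_2=\cO(\mu)$ implies
$\cR[\gamma_1]-\cR[\gamma_2]=\cO(\mu)$, as one sees by differentiating in the
direction $(\gamma_1-\gamma_2)/\mu$.

\subsection{The residuum}\label{3.1}

For the moment $\gamma=\cO(1)$ is any family of curves close to $\bar\gamma$.
Let $H_0[q]=-\frac12I[q]$. For $m\ge1$ and ${\bf e}=e_1\pm ie_2$, we define
\[
  H_{\pm m}[q] \,=\, c_m\sum\partial_{j_1}\cdots\partial_{j_m}
  I[q\,{\bf e}_{j_1}\cdots{\bf e}_{j_m}]~.
\]
These functions are harmonic off the curve and vanish at infinity. By
Lemma~\ref{line} the leading term of $H_0[q]$ is $q\log r$, and $c_m$ can be
chosen so that the leading term of $H_{\pm m}[q]$ is $qr^{-m}e^{\pm im\theta}$.
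Given finitely many functions $q_m(t,s)=\overline{q_{-m}(t,s)}$, we take
\begin{equation}\label{ansatz}
  u=U+\nabla\phi~,\qquad
  p=\frac1{2\eps^2}-\Theta-\partial_{\hat t}\phi-\frac12|u|^2~,\qquad
  \phi=\sum_m\eps^{|m|}H_m[q_m]~,
\end{equation}
where $\Theta=\frac12\div I[\partial_{\hat t}\gamma\times e_0]$. Since
$\partial_{\hat t}I[e_0]=\curl I[\partial_{\hat t}\gamma\times e_0]$, we have
$\partial_{\hat t}U=\nabla\Theta$ off the curve. Thus $u,p$ solve Euler's
equations exactly, and only the boundary conditions remain.

Let $W=\partial_{\hat t}\gamma+r\partial_{\hat t}e_r$ be the velocity of the
coordinate system, and let $\tilde u=\eps(u-W)$. The conditions at $R=\rho$ are
\begin{align}\label{kin}
  &\tilde u\cdot\eps\nabla(R-\rho)-\eps^2\partial_{\hat t}\rho \,=\, 0~,\\
  \label{bern}
  &\tfrac12(|\tilde u|^2-1)+\eps^2\Bigl(\Theta+W\cdot U
  +(\partial_{\hat t}+W\cdot\nabla)\phi-\tfrac12|W|^2\Bigr) \,=\, 0~.
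\end{align}
We call the two left-hand sides the {\em residuum}. The second one equals
$-\eps^2p$. If $q_m=\cO(\eps)$, it follows from \eqref{Uexp} that
\begin{equation}\label{utilde}
\begin{split}
  \tilde u \,=\, \frac{e_\theta}R&+\nabla_y\Bigl(q_0\log R
  +\sum_{m\ne0}q_mR^{-|m|}e^{im\theta}\Bigr)\\
  &+\eps\Bigl(P+\frac12(\kappa\cdot e_r)e_\theta-\frac b2\log R\Bigr)
  +\cO(\eps^2L)~,
\end{split}
\end{equation}
where $y=Re_r$ is the variable in the normal plane, and
\begin{equation}\label{Pdef}
  P \,=\, \frac L2\,b+U_*-\partial_{\hat t}\gamma~.
\end{equation}
The terms of order $1/r$ cancel in $\Theta+W\cdot U$, and the coefficient of
$\log r$ is a smooth function of $x$. As
$\partial_{\hat t}=\frac L2\partial_t$, we deduce that
\begin{equation}\label{Thetaexp}
  \Theta+W\cdot U-\tfrac12|W|^2 \,=\, L^2\alpha_0+\cO(L)~,\qquad
  \hbox{with }\alpha_0\hbox{ slow}~.
\end{equation}

\subsection{Deformation of the core}\label{3.2}

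We first disregard \eqref{Pdef} for the normal component, and treat the vector
$P^\perp$ displayed in \eqref{utilde} as an independent unknown. We write
\[
  \rho=1+\sum_{k=1}^n\eps^k\rho^k~,\qquad q_m=\sum_{k=1}^n\eps^kq_m^k~,\qquad
  \eps P^\perp=\sum_{k=1}^n\eps^kP^k~,
\]
where $\rho^k=\sum_{|m|\ne1}\rho^k_me^{im\theta}$. By Lemma~\ref{line} the
residuum has an expansion in powers of $\eps$, whose coefficients are
polynomials in $L$ and $e^{\pm i\theta}$. Each derivative in $s$ or $t$ comes
with at least one factor $\eps$. At order $\eps^k$, equations \eqref{kin},
\eqref{bern} therefore read
\begin{equation}\label{modes}
\begin{split}
  q_0^k-\sum_m\bigl(|m|q_m^k+im\rho_m^k\bigr)e^{im\theta}+P^k\cdot e_r
  \,&=\, f^k~,\\
  \sum_m\bigl(imq_m^k-\rho_m^k\bigr)e^{im\theta}+P^k\cdot e_\theta \,&=\, g^k~,
\end{split}
\end{equation}
where $f^k,g^k$ are determined by $\gamma$ and by the previous orders.

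This system is always uniquely solvable. For $|m|\ge2$ its determinant is
$|m|-m^2\ne0$. For $m=0$ it gives $q_0^k$ and $\rho_0^k$. For $|m|=1$, writing
$\sum_{|m|=1}q^k_me^{im\theta}={\bf q}^k\cdot e_r$, it prescribes the normal
vectors $P^k-{\bf q}^k$ and $P^k+{\bf q}^k$. By induction all coefficients are
polynomials in $L$ whose coefficients are regular maps of $\gamma$, and the
residuum is $\cO(\eps^n)$.

The first two orders must be examined more closely. We have $f^1=0$ and
$g^1=-\frac12\kappa\cdot e_r=-\frac12b\cdot e_\theta$. Hence
\begin{equation}\label{first}
  \rho^1=0~,\qquad P^1={\bf q}^1=-\tfrac14b~,\qquad q^1_m=0\quad(|m|\ne1)~.
\end{equation}
In particular the term of order $\eps$ in $\tilde u\cdot e_\theta$ vanishes at
$R=1$. At the next order, a factor $L^2$ can only come from \eqref{Thetaexp}
and from $(P\cdot e_0)^2$. Both contributions are independent of $\theta$ and
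enter $g^2$, so they only affect $\rho^2_0$. All other coefficients of order
two are $\cO(L)$.

We can now describe the three quantities that govern stability. Let
$j=\lambda R(1-\eps R\kappa\cdot e_r)$ be the Jacobian of our coordinates. At
$R=\rho$ we set
\[
  v=(v^\theta,v^z)=(\tilde u\cdot\eps\nabla\theta,\ \tilde u\cdot\nabla s)~,
  \qquad a=j^{-1}\partial_R(\eps^2p)~.
\]
By \eqref{utilde}, \eqref{Thetaexp}, \eqref{first}, there are slow functions
$\alpha_1,\dots,\alpha_5$, with $\alpha_4$ vector-valued, such that
\begin{equation}\label{struct}
\begin{array}{ll}
  \rho=1+\eps^2L^2\alpha_1+\cO(\eps^2L)~, &
  v^\theta=1+\eps^2L^2\alpha_2+\cO(\eps^2L)~,\\[1mm]
  v^z=\eps L\alpha_3+\cO(\eps^2L)~, &
  \lambda a=1+\eps\,\alpha_4\cdot e_r+\eps^2L^2\alpha_5+\cO(\eps^2L)~.
\end{array}
\end{equation}

\subsection{Motion of the axis}\label{3.3}

It remains to choose $\gamma$ so that \eqref{Pdef} agrees with the value
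$P^\perp=-\frac14b+\sum_{k\ge2}\eps^{k-1}P^k$ found above. The term $U_*$ is
smaller than the binormal velocity by a factor $1/L$ only, so it cannot be
removed by a finite expansion. We use the following Nash-Moser lemma, a version
of \cite{SR} with explicit constants, which is proved in Section~\ref{app}.

Let $\|\cdot\|_k$ be an increasing family of norms on a scale of Banach spaces.
We assume that there are smoothing operators $J_M$ with
$\|J_Mh\|_l\le CM^{l-k}\|h\|_k$ and $\|h-J_Mh\|_k\le CM^{k-l}\|h\|_l$ for
$k\le l$.

\begin{lemma}\label{NM}
Let $d\ge4$, and let $K$ exceed a constant depending only on $d$ and on the
smoothing estimates. Assume that, for smooth $h$ with $\|h\|_{3d}\le1/K$, the
map $F$ is $C^2$, that $F'(h)$ has a right inverse $\Lambda(h)$, and that for
$k\le26d$
\begin{gather*}
  \|F(h)\|_k\le K(1+\|h\|_{k+d})~,\qquad
  \|\Lambda(h)f\|_k\le K(\|f\|_{k+d}+\|h\|_{k+d}\|f\|_{2d})~,\\
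  \|F'(h)f\|_{2d}\le K\|f\|_{3d}~,\qquad
  \|F''(h)(f,f)\|_{2d}\le K\|f\|_{3d}^2~.
\end{gather*}
If $\|F(0)\|_{2d}\le K^{-10d}$, there is a sequence of smooth $h_i$, convergent
for $\|\cdot\|_{3d}$, such that $\|h_i\|_{3d}\le1/K$ and
$\|F(h_i)\|_{2d}\to0$.
\end{lemma}

As usual, estimates of this form, which are linear in the highest norms and
lose a fixed number of derivatives, are called {\em tame}.

\begin{proposition}\label{approx}
For any $n\ge3$ there are curves $\gamma\to\bar\gamma$ in $C^\infty$, and
functions $\rho,q_m$, such that the residuum of \eqref{ansatz} is
$\cO(\eps^n)$, and \eqref{law}, \eqref{struct} hold. If $\eps\le\eps_0(n,k)$,
the bounds on the derivatives of order at most $k$ in \eqref{struct} do not
depend on $n$.
\end{proposition}

\proof We write $\gamma=\bar\gamma+h_1\bar e_1+h_2\bar e_2$, and we take
$\delta=\eps^\vartheta$ with a small fixed $\vartheta>0$. By \eqref{Udelta} the
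equation to be solved is
\begin{equation}\label{axis}
  \partial_s\gamma\times\Bigl\{\partial_t\gamma
  -\Bigl(1-\vartheta+\frac1{2L}\Bigr)b-\frac2L\,U_\delta\Bigr\}
  \,=\, \delta\,\cR[\gamma]~,
\end{equation}
where $\cR$ is regular uniformly in $\eps$. Both sides are orthogonal to $e_0$,
so it suffices to take the components along $\bar e_1,\bar e_2$. We write the
result as $F(h)=\delta\cR(h)$. By \eqref{BF} and \eqref{Udelta},
$F(0)=\cO(1/L)$.

\medskip\noindent{\bf Step 1:} {\sl Structure of $F$.} Let
$d_1=\int_0^1\partial_s\gamma(s+x\sigma)\dd x$ and
$d_2=\int_0^1x\,\partial_s^2\gamma(s+x\sigma)\dd x$. Then
\begin{equation}\label{divdiff}
  U_\delta \,=\, \frac12\int_{-\ell/2}^{\ell/2}
  \frac{\sigma^2\,d_1\times d_2}{(\sigma^2|d_1|^2+\delta^2)^{3/2}}\dd\sigma~,
\end{equation}
and $|d_1|\ge c$ because the curve is embedded. The integrand is
$(|\sigma|+\delta)^{-1}$ times a uniformly smooth function of $(d_1,d_2)$.
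Hence $U_\delta/L$ and its differentials obey the tame estimates of a
quasilinear differential operator of order two, with an additional factor
$\vartheta+1/L$.

Next, $\partial_s\gamma\times b$ is the $L^2$ gradient of the length, and
$\partial_s\gamma\times U_\delta$ is the $L^2$ gradient of
$\frac14\oint I_\delta[e_0]\cdot{\rm d}\gamma$. Their contributions to $F'(h)$
are thus symmetric. The components of $\partial_s\gamma\times\partial_t\gamma$
are affine in $(\partial_th,\partial_sh)$, with antisymmetric coefficient
matrices depending on $(t,s,h)$. Therefore
\[
  F'(h)\eta \,=\, m\,{\mathbb J}\,\partial_t\eta-\cA\eta+{\bf c}\,\eta~,
\]
where $m$ is a function close to $1$, ${\mathbb J}$ is the rotation by $\pi/2$,
${\bf c}$ is a matrix, and $\cA$ is a symmetric operator. The operator $\cA$
and its iterated commutators with $\partial_s,\partial_t$ map $H^2$ to $L^2$
with tame bounds. By symmetry and interpolation they also map $H^1$ to
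$H^{-1}$. The Hessian of the length is at least
$c\|\partial_s\eta\|^2-C\|\eta\|^2$, while the nonlocal part is at most
$C(\vartheta+1/L)\|\eta\|_{H^1}^2$. We fix $\vartheta$ small and add a constant
to both $\cA$ and ${\bf c}$, so that
$\langle\cA\eta,\eta\rangle\ge c\|\eta\|_{H^1}^2$.

\medskip\noindent{\bf Step 2:} {\sl The linearized equation.} Consider
$F'(h)\eta=f$ with $\eta(0)=0$. Pairing with $\partial_t\eta$, and using the
equation once more, gives
$\langle\cA\eta,\partial_t\eta\rangle=\langle f-{\bf c}\eta,
m^{-1}{\mathbb J}\cA\eta\rangle$. Thus
\begin{equation}\label{H1}
  \frac{\rm d}{{\rm d}t}\langle\cA\eta,\eta\rangle^{1/2}
  \,\le\, C(\|\eta\|_{H^1}+\|f\|_{H^1})~.
\end{equation}
We give weight $1$ to $\partial_s$ and weight $2$ to $\partial_t$, and we use
the corresponding Sobolev norms on $[0,T]\times\torus$. Coercivity, applied to
$\partial_s^i\partial_t^l\eta$, bounds $\|\partial_t^l\eta\|_{H^{i+1}}$ by
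$C\|\partial_t^{l+1}\eta\|_{H^{i-1}}$, up to derivatives of $f$ and derivatives
of $\eta$ of lower weight. Up to such terms, $\|\partial_t^k\eta\|_{H^1}$
therefore controls all derivatives of weight $2k+1$.

We now apply \eqref{H1} to $\partial_t^k\eta$, whose initial value is given by
the equation. The $H^1$ norm of the commutators involves derivatives of $\eta$
of weight at most $2k+1$, and those of top weight have bounded coefficients.
Gronwall's lemma, induction on $k$ and interpolation give tame estimates of
every order for $\eta=\Lambda(h)f$, uniformly in $\eps$. For existence, the
substitution $\eta=m^{-1/2}\tilde\eta$ reduces to $m=1$, and then the
Fourier-Galerkin approximations obey the same estimates.

\medskip\noindent{\bf Step 3:} {\sl Conclusion.} For each large $d$,
Lemma~\ref{NM} applies with $K=c_dL^{1/(10d)}$ when $\eps$ is small. Letting
$d\to\infty$ slowly as $\eps\to0$, we obtain $h^0\to0$ in $C^\infty$ with
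$F(h^0)=\cO(\eps)$. We then set
\[
  h^{i+1} \,=\, h^i-\Lambda(h^0)\bigl(F(h^i)-\delta\cR(h^i)\bigr)~.
\]
By induction $h^i-h^0=\cO(\delta)$ and
$F(h^i)-\delta\cR(h^i)=\cO(\delta^{i+1})$. After finitely many steps the error
in \eqref{axis} is $\cO(\eps^n)$, and so is the residuum. The other assertions
follow from Section~\ref{3.2}, since $\gamma\to\bar\gamma$ and the orders
$k\ge3$ contribute $\cO(\eps^3L^C)$. \QED

\section{Control of the remainder}\label{sec4}

From now on we measure lengths in units of $\eps$ and time in units of
$\eps^2$, so that $p\to\frac12$ at infinity. We set $z=s/\eps$ and
$\xi=(\theta,z)$. The free surface is
\[
  X(\tau,\xi)=\Gamma+\rho e_r~,\qquad \Gamma=\gamma/\eps~,\qquad
  0\le\tau\le\tau_*=2T/(\eps^2L)~.
\]
Sobolev spaces refer to the flat torus of the variable $\xi$, and $\|\cdot\|_k$
is the $H^k$ norm in $(\tau,\xi)$. The symbol $\cO$ now controls the
derivatives in $(\tau,\xi)$ up to a large fixed order.

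\subsection{The linearized system}\label{4.1}

We keep the curve $\gamma$ of Proposition~\ref{approx} and the formulas
\eqref{ansatz} for $u,p$. However, $\phi$ is now the decaying harmonic function
outside the cavity with an arbitrary trace $\psi$. The unknown is
$Z=(\rho,\psi)$, and Proposition~\ref{approx} provides an approximation
$Z^\app$.

Let $N$ be the Dirichlet-Neumann operator, defined by
$\langle N\psi,\psi\rangle=\int|\nabla\phi|^2\dd x$ for the scalar product of
$L^2({\rm d}\xi)$. Let $(u^R,v)$ be the components of $u-W$ in the coordinates
$(R,\xi)$, and let $D=\partial_\tau+v\cdot\nabla_\xi$. The boundary conditions
are equivalent to $F(Z)=0$, where, at $R=\rho$,
\[
  F_1=j\,(D\rho-u^R)~,\qquad F_2=-p+\phi_RF_1~,\qquad
  \phi_R:=j^{-1}\partial_R\phi~.
\]

As in the theory of water waves \cite{La}, we linearize using the good unknowns
$\eta=j\,\delta\rho$ and $\varphi=\delta\psi-\phi_R\eta$. The latter is the
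trace of $\delta\phi$. Incompressibility reads
$\partial_\tau j+\partial_R(ju^R)+\div_\xi(jv)=0$, and gives the first formula
below. The second follows from the identity
$D\varphi=-\delta p+j^{-1}F_1\partial_R\delta\phi$, where $\delta p$ is the
variation at a fixed point:
\begin{equation}\label{lin}
\begin{split}
  D\eta+(\div v)\eta+N\varphi \,&=\, \delta F_1~,\\
  D\varphi-a\eta \,&=\, \delta F_2-\phi_R\,\delta F_1~,
\end{split}
\qquad\quad a=j^{-1}(\partial_Rp-F_1\partial_R\phi_R)~.
\end{equation}
In Sections~\ref{4.2} and \ref{4.3} we only assume that $\rho,v,a$ are smooth
and satisfy \eqref{struct}. Note that $D\alpha=\cO(\eps^2L)$ if $\alpha$ is
slow, and that $\nabla_\xi v=\cO(\eps^2L)$.

A dot will denote the time derivative in Lagrangian coordinates for $v$. It
acts as $D$ on functions such as $\varphi$, as $D+\div v$ on densities such as
$\eta$, and on operators by Leibniz' rule. On $f_1=a^{-1/2}\varphi$ and
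$f_2=a^{1/2}\eta$ it acts as $D+\frac12\div v$, which corresponds to a unitary
change of variables in $L^2$. Without source terms, \eqref{lin} becomes
\begin{equation}\label{osc}
  \dot f_1=f_2-\beta f_1~,\qquad \dot f_2=-Af_1+\beta f_2~,
\end{equation}
where
\begin{equation}\label{beta}
  A=a^{1/2}Na^{1/2}~,\qquad
  \beta=\tfrac12(D\log a-\div v)=\tfrac\eps2\,\alpha_4\cdot e_\theta
  +\cO(\eps^2L)~.
\end{equation}
In particular $\beta$ and $D\beta$ are $\cO(\eps)$, and
$D^2\beta+\beta=\cO(\eps^2L)$.

\subsection{The Dirichlet-Neumann operator of a thin tube}\label{4.2}

For a positive operator $A$ we write $\|B\|_A=\|A^{-1/2}BA^{-1/2}\|$. Let $E_0$
be the average in $\theta$, and let $E_1=1-E_0$. We introduce the small
parameters
\[
  \mu_1=\eps L^{1/2}~,\qquad \mu_2=\eps^2L^{3/2}~.
\]
The next result says that, to leading order, $A$ oscillates with frequency $1$.

\begin{proposition}\label{DN}
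We have
\begin{gather}\label{Abounds}
  cL^{-1}\|f\|_{H^{1/2}}^2\le\langle Af,f\rangle\le C\|f\|_{H^{1/2}}^2~,\\
  \label{gap}
  \langle Af,f\rangle\ge(1-C\eps^{1/2})\|f\|_{L^2}^2\qquad\hbox{if }E_0f=0~,\\
  \label{harm}
  \|\dot A\|_A+\|\ddot A\|_A\le C\mu_1~,\qquad
  \|\dddot A+\dot A\|_A+\|\dot A-[\partial_\theta,A]\|_A\le C\mu_2~.
\end{gather}
\end{proposition}

\proof Let $N_0$ be the Dirichlet-Neumann operator of the cavity. Let $\cS$ be
the single layer operator, with kernel $(4\pi)^{-1}Q^{-1/2}$, where
$Q=|X-X'|^2$ and a prime denotes evaluation at $\xi'=\xi+\zeta$. The jump
relation is
\begin{equation}\label{jump}
  \cS^{-1} \,=\, N+N_0~.
\end{equation}
We first prove \eqref{harm} for $\cS$ and $N_0$. We shall use repeatedly that
\eqref{harm} is preserved by maps which are analytic and bounded on a ball of
fixed radius in the relevant norms. This follows from the chain rule, since the
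nonlinear terms are bounded by $C\mu_1^2\le C\mu_2$.

\medskip\noindent{\bf Step 1:} {\sl Classes of kernels.} Let $\fB$ be the class
of functions $f(\tau,\xi,\zeta)$ such that
\[
  |\partial_{\tau,\xi}^i\partial_\zeta^lf| \,\le\, C\min(1,|\zeta|)^{-|l|}~.
\]
Let $\fB_0$ be defined likewise, with the additional factor
$(1+|\zeta|)^{-1}+\eps|\zeta|$ on the right. Let $\fB_1$ consist of the sums
$f(\tau,\xi)+\tilde f(\tau,\xi')+f_0$ with $f,\tilde f=\cO(1)$ and
$f_0\in\fB_0$. The derivative $D$, acting on both points, preserves these
classes.

Since $\gamma$ is embedded, $Q$ is comparable to $|\zeta|^2$. If $f\in\fB$, the
part $|\zeta|\lesssim1$ of the kernel $fQ^{-1/2}$ defines a pseudodifferential
operator of order $-1$. The remaining part and its derivatives are estimated by
Schur's test. Hence the norm from $H^{-1/2}$ to $H^{1/2}$ is at most $CL$ if
$f\in\fB$, and at most $C$ if $f\in\fB_0$. By Dirichlet's principle $N+N_0$ is
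bounded from $H^{1/2}$ to $H^{-1/2}$, so \eqref{jump} gives
\begin{equation}\label{Sbounds}
  c\|\eta\|_{H^{-1/2}}^2\le\langle\cS\eta,\eta\rangle\le
  CL\|\eta\|_{H^{-1/2}}^2~.
\end{equation}
Multiplication by a function $\cO(1)$ has thus norm at most $CL^{1/2}$ for the
norm $\langle\cS\eta,\eta\rangle^{1/2}$. Identifying kernels with operators, we
conclude that
\begin{equation}\label{classes}
  \|fQ^{-1/2}\|_\cS\le CL\quad(f\in\fB)~,\qquad
  \|fQ^{-1/2}\|_\cS\le CL^{1/2}\quad(f\in\fB_1)~.
\end{equation}

\medskip\noindent{\bf Step 2:} {\sl The single layer.} By \eqref{struct},
\[
  DX \,=\, \eps L\,{\bf w}+\nu\rho\,e_\theta+\cO(\eps^2L)~,\qquad
  \nu=1+\eps^2L^2\alpha_2~,
\]
where ${\bf w}$ is slow. We insert this into
$\sigma:=DQ/Q=2(X-X')\cdot(DX-DX')/Q$. The remainder contributes an element of
$\eps^2L\,\fB_0$. Since $X'-X=\zeta_z\partial_s\gamma+\cO(1+\eps\zeta_z^2)$,
the first term contributes
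$2\eps^2L\lambda^{-2}\partial_s{\bf w}\cdot\partial_s\gamma$, modulo
$\eps^2L\,\fB_0$. For the second term we use the identity
\[
  (X-X')\cdot(\nu\rho e_\theta-\nu'\rho'e_\theta')
  =(\Gamma-\Gamma')\cdot(\nu\rho e_\theta-\nu'\rho'e_\theta')
  -\rho\rho'(\nu e_0-\nu'e_0')\cdot(e_r\times e_r')~.
\]
The function $(e_0-e_0')\cdot(e_r\times e_r')$ vanishes to second order at
$s=s'$, and $\nu-\nu'=\cO(\eps^3L^2|\zeta|)$. So the last term lies in
$\eps^2Q\,\fB$. Moreover
\[
  (\Gamma'-\Gamma)\cdot e_\theta \,=\, \tfrac12\eps\lambda^2\zeta_z^2
  \bigl(\kappa\cdot e_\theta+\cO(\eps|\zeta_z|)\bigr)~,
\]
and similarly with the two points exchanged. Setting
$Q_1=2(\Gamma-\Gamma')\cdot(e_\theta-e_\theta')$, we obtain
\[
  Q_1/Q\in\eps\,\fB_1~,\qquad
  \sigma-Q_1/Q\in\eps^2L\,\fB_1+\eps^2\fB~.
\]
Now $(\partial_\theta+\partial_{\theta'})^2Q_1=-Q_1$. The derivative
$D-\partial_\theta-\partial_{\theta'}$ sends $Q_1$ and
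$(\partial_\theta+\partial_{\theta'})Q_1$ into $\eps^3L^2Q\,\fB$, and each
derivative falling on $1/Q$ gains a factor $\eps$. Hence
$D^2\sigma+\sigma\in\eps^2L\,\fB_1+\eps^2\fB$. As
$DQ^{-1/2}=-\frac12\sigma Q^{-1/2}$, the bounds on $\dot\cS$, $\ddot\cS$ and
$\dddot\cS+\dot\cS$ follow from \eqref{classes}. Replacing $D$ with
$D-\partial_\theta$ replaces $\nu$ with $\nu-1$ in this computation. The term
$Q_1$ then disappears, which gives the bound on
$\dot\cS-[\partial_\theta,\cS]$.

\medskip\noindent{\bf Step 3:} {\sl The cavity.} In the coordinates $(y,z)$ the
Dirichlet integral is
\begin{equation}\label{dirichlet}
  \int\Bigl(J|\nabla_y\phi|^2
  +J^{-1}|\partial_z\phi-\eps\alpha_6\,\partial_\theta\phi|^2\Bigr)\dd y\dd z~,
  \qquad J=\lambda(1-\eps\kappa\cdot y)~,
\end{equation}
where $\alpha_6=\partial_se_1\cdot e_2$. In the cavity, its coefficient matrix
is ${\sf M}_0+\eps{\sf M}_1+\cO(\eps^2)$. Here ${\sf M}_0$ is invariant under
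rotations of $y$, ${\sf M}_1$ is a first angular harmonic, and both depend on
$\tau,z$ only through $t,s$.

The motion of the surface particles extends to a flow of the cavity, with
velocity $\nu\partial_\theta+\eps L\alpha_3\partial_z+\cO(\eps^2L)$. The
$k$-th derivative of the coefficients along this flow, for $k=1,2,3$, is the
$k$-th derivative of $\eps{\sf M}_1$ under rotations, up to $\cO(\eps^2L)$. So
the coefficients satisfy the analog of \eqref{harm} in $L^\infty$. By the
Lax-Milgram lemma the form $N_0$ depends analytically on the coefficients, with
bounds relative to $N_0$ itself. Thus $N_0$ satisfies \eqref{harm}.

\medskip\noindent{\bf Step 4:} {\sl Conclusion.} We have $N_0\le CN$. Indeed, a
function on $\{\rho<R<2\}$ can be extended to the cavity by reflection near the
surface, and by its mean over the annular cross-section near the axis. By
Poincar\'e's inequality this increases the Dirichlet integral by a bounded
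factor. Hence $N$ is comparable to $\cS^{-1}$, and \eqref{Abounds} follows from
\eqref{Sbounds}.

By \eqref{jump}, $N$ satisfies \eqref{harm}. So does $A$, by \eqref{beta},
because multiplication by a function $\cO(1)$ has norm at most $CL^{1/2}$ for
the norm $\langle Af,f\rangle^{1/2}$.

Finally, on the planar annulus $1<R<R_1$, a Fourier expansion shows that
\[
  \int|\nabla_y\phi|^2\dd y \,\ge\, \frac{R_1^2-1}{R_1^2+1}
  \int_{R=1}|E_1\phi|^2\dd\theta~.
\]
We use this in \eqref{dirichlet} with $R_1=\eps^{-1/2}$, after dividing $R$ by
$\rho$. Since $\lambda a=1+\cO(\eps)$, we obtain \eqref{gap}. \QED

\subsection{Energy estimates}\label{4.3}

Let $V=(\varphi,\eta)$ and $Y^k=H^{k+1/4}\times H^{k-1/4}$. We denote by $G$
the pair of right-hand sides in the equations \eqref{lin} for $\varphi$ and
$\eta$.

\begin{proposition}\label{energy}
There are Hilbert norms $|\cdot|_\tau$ such that
\[
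  cL^{-1/4}\|V\|_{Y^0}\le|V|_\tau\le CL^{1/4}\|V\|_{Y^0}~,
\]
and such that every smooth solution of \eqref{lin} satisfies
\begin{equation}\label{growth}
  \frac{\rm d}{{\rm d}\tau}|V|_\tau \,\le\, C\eps^2L^2\,|V|_\tau+|G|_\tau~.
\end{equation}
\end{proposition}

\proof It suffices to treat the case $G=0$. Let $\omega=A^{1/2}$. By
\eqref{Abounds} we have $\omega\ge g:=cL^{-1/2}$. Note that $\mu_1^2/g\le C\mu_2$
and $\mu_2/g\le C\eps^2L^2$.

\medskip\noindent{\bf Step 1:} {\sl The wave action.} Our starting point is
$\|w\|_{L^2}^2$, where
\[
  w \,=\, w_1+iw_2 \,=\, A^{1/4}f_1+iA^{-1/4}f_2~.
\]
This is the wave action of \cite{BG}. By \eqref{Abounds} and interpolation,
$\|w\|$ is comparable to $\|V\|_{Y^0}$ up to the stated factors. From
\eqref{osc} we find
\[
  \dot w_1=\omega w_2+Mw_1~,\qquad \dot w_2=-\omega w_1-M^*w_2~,\qquad
  M=(A^{1/4})^{\displaystyle\cdot}A^{-1/4}-A^{1/4}\beta A^{-1/4}~.
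\]
To estimate $M$ we use the analyticity of fractional powers, as in \cite{Ka}.
If $\tilde B=A^{-1/2}BA^{-1/2}$ has norm at most $\frac12$, then
\begin{equation}\label{frac}
  (A+B)^{1/4}A^{-1/4} \,=\, 1+c\int_0^\infty\frac{A^{1/2}}{x+A}\,
  \tilde B\Bigl(1+\frac A{x+A}\tilde B\Bigr)^{-1}\,
  \frac{x^{1/4}A^{1/4}}{x+A}\dd x~.
\end{equation}
By the spectral theorem, each outer factor maps $L^2$ boundedly into
$L^2({\rm d}x;L^2)$. So \eqref{frac} is a bounded analytic function of
$\tilde B$, with universal constants. We also have
$\|A^{1/4}fA^{-1/4}\|\le CL^{1/4}$ if $f=\cO(1)$. From \eqref{beta} and
\eqref{harm} we deduce
\begin{equation}\label{Mbounds}
  \|M\|+\|\dot M\|\le C\mu_1~,\qquad \|\ddot M+M\|\le C\mu_2~.
\end{equation}
Let $S=M+M^*$, and let $(\cdot,\cdot)$ be the complex {\em bilinear} extension
of the scalar product. Then
\begin{equation}\label{action}
  \frac{\rm d}{{\rm d}\tau}\|w\|^2={\rm Re}\,(Sw,w)~,\qquad
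  \|\dot w+i\omega w\|\le C\mu_1\|w\|~.
\end{equation}
The right-hand side of the first equation is of size $\mu_1\|w\|^2$, which is
far too large. It will be compensated in Step 3.

\medskip\noindent{\bf Step 2:} {\sl Absence of resonance.} Let $\chi$ be a
smooth cut-off at scale $g$, equal to $1$ below $1-g/2$ and to $0$ above
$1-g/4$. Let $\Pi=\chi(\omega)$. We claim that
\begin{equation}\label{select}
  \|\Pi S\Pi\| \,\le\, C\mu_2~.
\end{equation}
By \eqref{harm}, $\|[\partial_\theta,A]\|_A\le C\mu_1$. Thus $A$ is within
$C\mu_1$, in the norm $\|\cdot\|_A$, of its average under rotations, which
commutes with $E_0$. It follows that $E_0$ is bounded for the norm
$\langle Af,f\rangle^{1/2}$, and that $\|E_1AE_0\|_A\le C\mu_1$.

Let $A_1=E_1AE_1$, acting on the range of $E_1$, and let
$\Xi=A_1^{1/2}E_1\Pi A^{-1/2}$. Since $\Pi$ commutes with $A$,
\[
  \Xi \,=\, A_1^{-1}\Xi A-A_1^{-1/2}E_1AE_0\,\Pi A^{-1/2}~.
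\]
We have $A_1\ge1-C\eps^{1/2}$ by \eqref{gap}, whereas $A\le(1-g/4)^2$ on the
range of $\Pi$. Hence $\|\Xi\|\le C\mu_1/g$, and also
$\|E_1\Pi\|\le C\mu_1/g$. In other words, the waves of low frequency are nearly
axisymmetric.

Now $E_0[\partial_\theta,A]E_0=0$, so \eqref{harm} gives
$\|\Pi\dot A\Pi\|_A\le C(\mu_2+\mu_1^2/g)\le C\mu_2$. By \eqref{frac}, the
corresponding part of $\Pi M\Pi$ obeys the same bound. Similarly
$\|E_0\beta E_0\|\le C\eps^2L$, so that
\[
  \|\Pi A^{1/4}\beta A^{-1/4}\Pi\| \,\le\,
  Cg^{-1/2}(\eps^2L+\eps\mu_1/g) \,\le\, C\mu_2~.
\]
This proves \eqref{select}.

\medskip\noindent{\bf Step 3:} {\sl The correction.} Let
$S_\pm=\frac12(S\mp i\dot S)$. Then $S=S_++S_-$, and
$\|\dot S_\pm\mp iS_\pm\|\le C\mu_2$ by \eqref{Mbounds}. We define
\begin{equation}\label{corr}
  \cC_\pm \,=\, \int_0^\infty e^{\pm x}\,e^{-x\omega}
  \bigl\{(1-\Pi)S_\pm+\Pi S_\pm(1-\Pi)\bigr\}e^{-x\omega}\dd x~.
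\end{equation}
In each term one exponential acts where $\omega\ge1-g/2$, and the other where
$\omega\ge g$. So the integral converges, $\|\cC_\pm\|\le C\mu_1/g\le C\eps L$,
and
\begin{equation}\label{homol}
  \omega\,\cC_\pm+\cC_\pm\omega\mp\cC_\pm \,=\, S_\pm-\Pi S_\pm\Pi~.
\end{equation}

We next differentiate \eqref{corr} in time. The operator
$(\log A)^{\displaystyle\cdot}=\int_0^\infty(x+A)^{-1}\dot A(x+A)^{-1}\dd x$
has norm at most $\|\dot A\|_A$. By Fourier inversion and Duhamel's formula,
\[
  \|h(\log\omega)^{\displaystyle\cdot}\| \,\le\,
  C\mu_1\|\widehat{h'}\|_{L^1} \,\le\,
  C\mu_1\|h'\|_{L^2}^{1/2}\|h''\|_{L^2}^{1/2}~.
\]
We apply this to the functions of $\omega$ in \eqref{corr}, which we may cut
off smoothly below $g$ so that they vanish for $\omega\le3g/4$. If such a
function is supported in $\omega\ge\omega_*$, with $\omega_*=1-g/2$ or $3g/4$,
its time derivative is bounded by $C\mu_1(x+1/g)e^{-x\omega_*}$. Therefore
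\[
  \|\dot\cC_\pm\mp i\cC_\pm\| \,\le\,
  C\int_0^\infty\bigl(\mu_2+\mu_1^2(x+1/g)\bigr)e^{-gx/4}\dd x
  \,\le\, C\eps^2L^2~.
\]
Combining this with \eqref{action} and \eqref{homol}, we find for
$\cC=\cC_++\cC_-$
\[
  \Bigl|\frac{\rm d}{{\rm d}\tau}(\cC w,w)+i\bigl((S-\Pi S\Pi)w,w\bigr)\Bigr|
  \,\le\, C\eps^2L^2\|w\|^2~.
\]
We finally set $|V|_\tau^2=\|w\|^2+{\rm Im}\,(\cC w,w)$, which is comparable to
$\|w\|^2$. In its time derivative the two terms involving $(Sw,w)$ cancel, and
\eqref{growth} follows from \eqref{select}. \QED

\subsection{End of the proof of Theorem~\ref{thm2}}\label{4.4}

It remains to pass to higher norms and to apply Lemma~\ref{NM} to
$h\mapsto F(Z^\app+h)$. Here we can afford to lose powers of $\eps$. We denote
by $K$ any constant of the form $\eps^{-C}$, where $C$ may depend on the number
of derivatives involved but {\em not on $n$}. We assume that $\|h\|_{3d}\le1/K$
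with $d$ large. We set $\cB_k=1+\|h\|_{k+d_0}$, where $d_0$ is a sufficiently
large fixed integer.

\begin{lemma}\label{tame}
The maps $F,F',F''$ and the coefficients $j,\phi_R,v,a$ satisfy tame estimates
with constants $K$. Any $k$-fold commutator of $N$ with
$\partial_\tau,\partial_\theta,\partial_z$ maps $H^{\sigma+1}$ to $H^\sigma$
for $|\sigma|\le\frac12$, with norm at most $K\cB_k$.
\end{lemma}

This standard fact is proved in Section~\ref{app}. If $K$ and $n$ are large
enough, the functions $\rho,v,a$ associated with $Z^\app+h$ differ by
$\cO(\eps^3)$ from those of Section~\ref{sec3}. They thus satisfy
\eqref{struct}, and Proposition~\ref{energy} applies with a constant
independent of $n$ and $h$.

We solve \eqref{lin} with zero initial data. In Lagrangian coordinates this is
a linear wave equation with smooth coefficients and positive operator $N$, so
Galerkin's method gives a smooth solution. As $\eps^2L^2\tau_*=2TL$, inequality
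\eqref{growth} yields
\begin{equation}\label{base}
  \sup_\tau\|V\|_{Y^0} \,\le\, K\sup_\tau\|G\|_{Y^0}~.
\end{equation}

We now apply up to $k$ derivatives in $\xi$ to \eqref{lin}. The only
commutators of top order are those containing a single derivative of $v$, and
$\nabla_\xi v=\cO(\eps^2L)$. Those involving $N$ or $a$ gain half a derivative
in the scale $Y^k$. By Lemma~\ref{tame} their total $Y^0$ norm is at most
\[
  C_k\eps^2L\|V\|_{Y^k}+K\sum_{i=1}^k\cB_i\|V\|_{Y^{k-i+1/2}}
  \,\le\, 2C_k\eps^2L\|V\|_{Y^k}+K\cB_{k+1}\|V\|_{Y^0}~.
\]
In the last step we used the interpolation inequality
$\cB_i\le C\cB_{k+1}^{(i-1)/k}$, interpolation between $Y^0$ and $Y^k$, and
Young's inequality. Passing to the norms $|\cdot|_\tau$ costs a factor
$L^{1/2}$, so the growth rate in \eqref{growth} is only increased by
$C_k\eps^2L^{3/2}$. Using \eqref{base}, we obtain
\[
  \sup_\tau\|V\|_{Y^k} \,\le\,
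  K\Bigl(\sup_\tau\|G\|_{Y^k}+\cB_{k+1}\sup_\tau\|G\|_{Y^0}\Bigr)~.
\]
Time derivatives are recovered from \eqref{lin} by induction, each at the cost
of one derivative in $\xi$. Returning to $\delta\rho=\eta/j$ and
$\delta\psi=\varphi+\phi_R\eta$, we get a tame right inverse of $F'$ with
constants $K$.

We can now fix the parameters. We first choose $d$ large compared with the
integer $k$ of the theorem. We then choose $K=\eps^{-C_*}$ so that the
hypotheses of Lemma~\ref{NM} hold, with $C_*\ge2k+10$. The smoothing estimates
are uniform in $\eps$, since the sides of the $(\tau,\xi)$ domain are bounded
from below. By Proposition~\ref{approx},
$\|F(Z^\app)\|_{2d}\le C_n\eps^{n-2}$. This is smaller than $K^{-10d}$ if we
take $n>10dC_*+2$ and $\eps$ small. Lemma~\ref{NM} thus provides an exact
solution $Z$ with
\[
  \|Z-Z^\app\|_{3d} \,\le\, \eps^{C_*}~.
\]

In the original variables, \eqref{ansatz} is then a classical solution of
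\eqref{Euler} with finite energy, and \eqref{law} follows from
Proposition~\ref{approx}. On the free surface, whose area is of order $\eps$,
we have $|\phi|\le C\eps$ and $|\nabla\phi|\le C$ by \eqref{first}. The bounds
on $u-U=\nabla\phi$ follow from the maximum principle and Green's formula. This
completes the proof of Theorem~\ref{thm2}. \QED

\section{Appendix}\label{app}

\noindent{\bf Proof of Lemma~\ref{line}.} The part of the curve which is far
from $x$ contributes a smooth function of $(x,\delta^2)$. On the remaining
part, the function $s'\mapsto|x-\gamma(s')|^2$ has a nondegenerate minimum
$r^2$ at $s'=s$. Its second derivative in arclength at that point is
$2(1-r\kappa\cdot e_r)$. By Morse's lemma with parameters we can write
$|x-\gamma(s')|^2=r^2+\sigma^2$, and the integral becomes
\[
  \int_{-\sigma_0}^{\sigma_0}\frac{f(x,\sigma)\dd\sigma}{(\varrho+\sigma^2)^{1/2}}~,
  \qquad f(x,0)=q(s)(1-r\kappa\cdot e_r)^{-1/2}~,
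\]
with $f$ smooth. We expand $f$ in powers of $\sigma$. Odd powers do not
contribute. The power $\sigma^{2k}$ gives $c_k\varrho^k\log\varrho$ plus an
analytic function of $\varrho$, with $c_0=-1$. A Taylor remainder of order
$2k+2$ gives a function which is $C^k$ in $\varrho\ge0$ and smooth in the other
variables. Its derivatives of order $k+l$ in $\varrho$ are
$\cO(\varrho^{-l})$. As $k$ is arbitrary, the lemma follows. \QED

\bigskip\noindent{\bf Proof of Lemma~\ref{NM}.} Let $M_0=K$,
$M_{i+1}=M_i^{3/2}$, $h_0=0$, and
\[
  f_i=-\Lambda(h_i)F(h_i)~,\qquad h_{i+1}=h_i+J_{M_i}f_i~.
\]
We show by induction that $e_i:=\|F(h_i)\|_{2d}\le M_i^{-10d}$ and
$b_i:=1+\|h_i\|_{27d}\le M_i^{6d}$. The hypotheses give $\|f_i\|_d\le2Ke_i$ and
$\|f_i\|_{25d}\le2K^2b_i$. Hence $\|h_{i+1}-h_i\|_{3d}\le CKM_i^{-8d}$, so the
iterates stay in the ball of radius $1/K$. Moreover
$b_{i+1}\le CK^2M_i^{2d}b_i\le M_i^{9d}=M_{i+1}^{6d}$. Finally, Taylor's
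formula gives
\begin{align*}
  e_{i+1} \,&\le\, K\|f_i-J_{M_i}f_i\|_{3d}+K\|J_{M_i}f_i\|_{3d}^2\\
  \,&\le\, CK^3\bigl(M_i^{-22d}b_i+M_i^{4d}e_i^2\bigr)
  \,\le\, M_i^{-15d} \,=\, M_{i+1}^{-10d}~,
\end{align*}
because $d\ge4$ and $M_i\ge K$ is large. \QED

\bigskip\noindent{\bf Proof of Lemma~\ref{tame}.} The commutators in question
are the derivatives of $N$ with respect to $\tau$ and to translations of $\xi$.
Near a given time, we pull the fluid domain back to a fixed domain. We use
diffeomorphisms which follow the tube, map $R=1$ onto $R=\rho$, realize the
translation on the boundary, and equal the identity outside a large ball.

The Dirichlet integral becomes
$\int{\sf M}\nabla\phi\cdot\nabla\phi$, where ${\sf M}$ is elliptic and depends
smoothly on $\rho$, $\nabla\rho$ and the parameters. The size of the domain and
all geometric constants are bounded by a power of $1/\eps$. The derivatives of
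order $k$ of ${\sf M}$ with respect to the parameters are thus bounded by
$K\cB_k$ in $W^{1,\infty}$.

By the Lax-Milgram lemma and $H^2$ regularity, the map ${\sf M}\mapsto N$ is
analytic from a ball of radius $1/K$ in $W^{1,\infty}$ into the bounded
operators from $H^{\sigma+1}$ to $H^\sigma$, for $\sigma=\pm\frac12$, and is
bounded by $K$. Cauchy's estimates, the chain rule and interpolation give the
second assertion. Derivatives with respect to $\rho$ are estimated in the same
way. Leibniz' rule then shows that $(\rho,\psi)\mapsto N\psi$ and its
differentials are tame.

By Laplace's equation, all derivatives of $\phi$ on the surface can be
expressed through $\rho$, $\psi$, $N\psi$ and their derivatives in
$(\tau,\xi)$. So $F,j,\phi_R,v,a$ are smooth functions of finitely many such
quantities, and the first assertion follows from Moser's composition
estimates. \QED

\end{document}
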